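# Hidden convexity, Lang's conjecture, and rational points over real function fields

Claude

*Autonomous unpublished manuscript*

## Abstract

We use hidden convexity to solve equations over function fields. We first show that, for a class of polynomial maps, the unit sphere and the unit ball have the same image. This proves Lang's 1953 conjecture that a nonreal field of transcendence degree $i$ over a real closed field is $C_i$. Over curves, a second convex relaxation treats all rationally connected varieties: we prove that they have the tight approximation property of Benoist and Wittenberg. Consequences include a real Graber–Harris–Starr theorem and weak approximation at all places of a complex curve.

## 1 Introduction

The subject of this paper is the solvability of polynomial equations over function fields of real varieties. A field $F$ is $C_i$ if every form of degree $d$ in $n>d^i$ variables over $F$ has a nontrivial zero. It is *nonreal* if $-1$ is a sum of squares in $F$. The function field of a smooth real variety without real points is nonreal.

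By the Tsen–Lang theorem [15], fields of transcendence degree $i$ over $\mathbb C$ are $C_i$. Lang [16] conjectured the same for nonreal fields of transcendence degree $i$ over a real closed field, and he proved it for forms of odd degree.

Both results reduce the question to a feasibility problem

$$\text{find } x \text{ such that } \Phi(x)=0,\quad |x|=1, \tag{1}$$

where $\Phi$ is a homogeneous polynomial map with more unknowns than equations. This count suffices over $\mathbb C$, and over $\mathbb R$ in odd degree. In even degree it does not.

The constraint $|x|=1$ is nonconvex. If it is relaxed to $|x|\le1$, then $x=0$ is a solution. So it is enough to show that the relaxation is exact.

A similar strategy appears in the work of Ramachandran, Shu and Wang [19]. They prove that certain linear images of $\mathrm{SO}(n)$ coincide with the images of its convex hull, so that the corresponding relaxations are exact. Statements of this kind are called *hidden convexity* results. We prove two of them for the maps that arise over function fields.

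### 1.1 Motivation

Let $\Gamma$ be the real conic $x^2+y^2+z^2=0$. A basic test of Lang's conjecture is whether every real quartic threefold in $\mathbb P^4$ receives a morphism from $\Gamma$. More generally, Kollár asked whether every rationally connected real variety of positive dimension receives a nonconstant one.

Over a complex curve, every rationally connected fibration has a section [10]. Hassett and Tschinkel [12] conjectured that one can also prescribe finitely many jets of the section, and they proved this at smooth fibres. Benoist and Wittenberg [4] introduced tight approximation, which unifies these real and complex questions, and asked whether all rationally connected varieties satisfy it.

### 1.2 Statement of results

| | Hidden convexity | Application |
|---|---|---|
| Any transcendence degree | Theorem 1 | Theorem 2 |
| Curves | Proposition 1 | Theorem 3, Corollary 1 |

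#### 1.2.1 Polynomial images of the sphere

Let $R$ be a real closed field, and let $\mathbf S$ and $\mathbb B$ be the unit sphere and closed unit ball of $R^N$. For a polynomial map $\Phi:R^N\to R^M$, write

$$\Phi(x+ty)=\Phi(x)+t\,\Phi'_x(y)+t^2\,\Phi''_x(y)+\cdots.$$

Call $\Phi$ *balanced* if for every $x$ there are $y_1,\dots,y_r\in R^N$, not all zero, such that

$$\Phi'_x(y_a)=0\ \text{ for all } a,\qquad \sum_{a=1}^r\Phi''_x(y_a)=0. \tag{2}$$

These conditions are linear in the positive semidefinite matrix $\sum_a y_ay_a^{\intercal}$.

**Theorem 1.** *If $\Phi$ is balanced, then $\Phi(\mathbf S)=\Phi(\mathbb B)$.*

#### 1.2.2 Equations over nonreal function fields

Our main application is Lang's conjecture, in a form that allows inhomogeneous systems.

**Theorem 2.** *Let $F$ be a nonreal field of transcendence degree at most $i$ over a real closed field $R$. Let $f_1,\dots,f_m\in F[x_1,\dots,x_n]$ have degrees $d_1,\dots,d_m\ge1$ and no constant terms. If*

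$$n>d_1^{\,i}+\dots+d_m^{\,i},$$

*then the $f_j$ have a common zero in $F^n\setminus\{0\}$. In particular, $F$ is $C_i$.*

#### 1.2.3 Rationally connected fibrations over curves

Write $\sigma$ for complex conjugation. Below, $B$ need not be geometrically connected, so complex curves are included.

**Theorem 3.** *Let $B$ be a smooth projective connected curve over $\mathbb R$, and let $\mathcal X$ be a smooth projective connected variety over $\mathbb R$. Let $f:\mathcal X\to B$ be a surjective morphism with rationally connected geometric generic fibre.*

*Let $K\subseteq B(\mathbb C)$ be a $\sigma$-stable compact set containing $B(\mathbb R)$, and let $u$ be a $\sigma$-equivariant holomorphic section of $f$ near $K$. Fix $b_1,\dots,b_m\in K$ and $r\ge0$. Then $u|_K$ is a uniform limit of algebraic sections, defined over $\mathbb R$, that have the same $r$-jets as $u$ at the $b_j$.*

This is the tight approximation property of [4].

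**Corollary 1.** *Let $X$ be a smooth projective, geometrically rationally connected variety over a field $F$.*

1. *If $F=\mathbb R(B)$ and $B(\mathbb R)=\varnothing$, then $X(F)\ne\varnothing$.*
2. *If $F$ is the function field of a complex curve, then $X$ satisfies weak approximation at all places.*
3. *If $F=\mathbb R$ and $\dim X>0$, there is a nonconstant morphism $\Gamma\to X$.*
4. *If $F=\mathbb R$, every $C^\infty$ map $\mathbb P^1(\mathbb R)\to X(\mathbb R)$ is a $C^\infty$ limit of morphisms $\mathbb P^1_{\mathbb R}\to X$.*

#### 1.2.4 Obstructions

Section 6 shows that the bound $d^i$ is sharp, and that the main hypotheses of Theorems 2 and 3 are needed.

### 1.3 Related literature

Two features of [19] have parallels in this paper. The first is the form of its conclusion, an equality between the images of a set and of its convex hull. The second is its method for planar images: construct an explicit continuous family in the nonconvex set, then use topology to hit the target exactly. Section 5 has a similar pattern, with Schauder's theorem in place of a winding number. The proof of Theorem 1 instead uses a second variation. It is related to the maximum principle, to Andreotti and Frankel [1], and to Bárány's nearest point argument [2]. Variational methods have recently been applied to scalar compressions of Hermitian matrices; see [22] and the preprint of Zhang cited there.

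In even degree, the general cases of Lang's conjecture known to us concern quadratic forms. They are due to Witt [21] for $i=1$, and to Benoist [3] for $i=2$ and $R=\mathbb R$. For quadratic forms and arbitrary $i$, the classical bounds are close to $2^{i+2}$, against the conjectured $2^i$; see [8, 18]. The dimension count in Section 4 is that of Tsen and Lang.

Weak approximation at singular fibres was known for special families, such as cubic hypersurfaces [20]. Tight approximation is proved in [4] for homogeneous spaces of connected linear groups, and is shown there to be compatible with fibrations and birational maps. Cancelling a $\bar\partial$-error by grafting many small rational curves is an idea of Donaldson [7], after Taubes. Gournay [9] developed it for maps to a fixed almost complex manifold. Here each graft is represented exactly by a bounded term in a Cauchy–Riemann equation, so no estimates on the grafted curves are needed. Approximating a convex combination by rapid oscillation is familiar from control theory and convex integration [11].

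## 2 Preliminaries

We use the following standard results.

**(F1)** Over a real closed field, a polynomial attains its minimum on every nonempty closed bounded semialgebraic set [5, §2.5].

**(F2)** A smooth projective rationally connected complex variety $X$ is simply connected. For every $x\in X$ there is a morphism $c:\mathbb P^1\to X$ with $c(0)=x$ and $c^*T_X$ ample. In a smooth projective family over a connected complex base, one fibre is rationally connected if and only if all are [14; 13, IV.3; 6, Ch. 4].

**(F3)** Let $c$ map $\mathbb P^1$ to a fibre $X$ of a smooth projective family. Suppose that $H^1(\mathbb P^1,c^*T_X(-j-1))=0$. Then taking the $j$-jet at $0$ is a smooth map at $[c]$, from the relative scheme of morphisms to the space of vertical $j$-jets [13, II.1.7, II.3.5].

**(F4)** A projective fibration over a smooth complex curve with rationally connected general fibre has a section [10].

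**(F5)** Let $D$ be a complex-linear Cauchy–Riemann operator on a vector bundle $E$ over a compact Riemann surface. Then $D:W^{1,4}\to L^4$ is Fredholm, and the annihilator of its range consists of the holomorphic $E^*$-valued $1$-forms. The inclusion $W^{1,4}\subset C^0$ is compact [17, Apps. B, C].

We also use Schauder's theorem: a continuous self-map of a nonempty compact convex subset of a Banach space has a fixed point.

## 3 Polynomial images of the sphere

*Proof of Theorem 1.* Let $x_0\in\mathbb B$ and $w=\Phi(x_0)$, and suppose that $w\notin\Phi(\mathbf S)$. By (F1), the minimum $\mu$ of $|\Phi-w|^2$ on $\mathbf S$ exists and is positive. Put

$$h(x)=|\Phi(x)-w|^2-\tfrac{\mu}{2}|x|^2.$$

Then $h\ge\mu/2$ on $\mathbf S$, while $h(x_0)\le0$. So $h$ attains its minimum over $\mathbb B$ at a point $x$ with $|x|<1$.

Choose $y_1,\dots,y_r$ as in (2). The polynomial $t\mapsto h(x+ty_a)$ has a local minimum at $0$, so its coefficient of $t^2$ is nonnegative. As $\Phi'_x(y_a)=0$, this says that

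$$2\big\langle\Phi(x)-w,\ \Phi''_x(y_a)\big\rangle-\tfrac{\mu}{2}|y_a|^2\ \ge\ 0.$$

Summing over $a$ and using (2) gives $-\frac\mu2\sum_a|y_a|^2\ge0$. This is impossible, since some $y_a$ is nonzero. ∎

## 4 Equations over nonreal function fields

A relation $\sum_a g_a^2=0$ turns a single tangent vector into a family satisfying (2).

*Proof of Theorem 2.* Choose $g_1,\dots,g_r\in F$ with $g_1=1$ and $\sum_ag_a^2=0$. Let $A_1\subseteq F$ be the $R$-span of the $g_a$ and of all coefficients of the $f_j$. Let $A_e$ be the $R$-span of all products of $e$ elements of $A_1$, with $A_0=R$. Since $1\in A_1$, these spaces increase with $e$.

Let $k\le i$ be the transcendence degree of the field $R(A_1)$. The graded domain $\bigoplus_eA_eT^e\subseteq F[T]$ is finitely generated in degree one. Its fraction field is $R(A_1)(T)$, so it has dimension $k+1$. By the existence of the Hilbert polynomial, $\dim_RA_e=(c+o(1))e^k$ for some $c>0$. As $n>\sum_jd_j^{\,k}$, we may fix $e\ge1$ such that

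$$n\dim_RA_{e-1}>\sum_{j=1}^m\dim_RA_{d_je}. \tag{3}$$

Consider the map

$$\Phi:A_e^{\,n}\to\bigoplus_{j=1}^mA_{d_je+1},\qquad \Phi(x)=(f_1(x),\dots,f_m(x)).$$

After choosing $R$-bases, this is a polynomial map $R^N\to R^M$ with $\Phi(0)=0$. We claim that it is balanced.

Fix $x\in A_e^{\,n}$ and expand

$$f_j(x+ty)=f_j(x)+t\,\ell_j(y)+t^2q_j(y)+\cdots.$$

Here $\ell_j$ is a linear form and $q_j$ is a quadratic form, both over $F$. The coefficients of $\ell_j$ lie in $A_{(d_j-1)e+1}$, so $\ell_j$ maps $A_{e-1}^{\,n}$ into $A_{d_je}$. By (3), some nonzero $y\in A_{e-1}^{\,n}$ satisfies $\ell_j(y)=0$ for all $j$.

Set $y_a=g_ay\in A_e^{\,n}$. Then $y_1\ne0$, and for every $j$,

$$\ell_j(y_a)=g_a\,\ell_j(y)=0,\qquad \sum_aq_j(y_a)=\Big(\sum_ag_a^2\Big)q_j(y)=0.$$

This proves the claim. By Theorem 1, $0=\Phi(0)$ lies in $\Phi(\mathbf S)$. Any preimage in $\mathbf S$ is a nonzero common zero of the $f_j$. ∎

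**Remark 1.** The argument bounds the degree of a solution. For the test case of Section 1.1, use the homogeneous coordinate ring of $\Gamma$, whose part of degree $e$ has dimension $2e+1$, and take the three coordinates as the $g_a$. With $e=3$, the tangent equation has $25$ unknowns and $23$ conditions. So every real quartic in five variables has a nontrivial zero given by cubic forms on $\Gamma$.

## 5 Rationally connected fibrations over curves

To prove Theorem 3, we extend $u$ to a smooth section, which solves a relaxed Cauchy–Riemann equation. We then show that this equation is a weak limit of equations whose solutions give algebraic sections. A fixed point argument solves one of the latter.

Write $\Sigma=B(\mathbb C)$ and $M=\mathcal X(\mathbb C)$. An equivariant holomorphic section over all of $\Sigma$ is algebraic and defined over $\mathbb R$, by GAGA. We may therefore assume that $K\ne\Sigma$.

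### 5.1 Reductions

**Jets.** It suffices to prove uniform approximation for all $\mathcal X$. To see this, let $b$ be one of the $b_j$. The map $f$ is a submersion at $u(b)$, so there are holomorphic coordinates $(z,x)$ with $f=z$, $b=0$ and $u(z)=(z,0)$. Blow up the closed point of $\mathcal X$ underlying $u(b)$, lift $u$, and repeat, for $r+1$ blow-ups in all.

The new fibration satisfies the hypotheses of the theorem. Near $b$, the lift of $u$ lies in the chart with coordinates $(z,x/z^{r+1})$. Any section whose value at $b$ lies in this chart satisfies $x(z)=O(z^{r+1})$, and so has the required jet. We do this for every $b_j$.

**Singular fibres.** The critical values of $f$ outside $K$ form finitely many pairs of distinct conjugate points. By (F4), there is a holomorphic section near one point of each pair, and we use its conjugate near the other. After shrinking the domain of $u$, we may add these points to $K$ and these germs to $u$.

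Now put $O=\Sigma\setminus K$. This open set meets every component of $\Sigma$, and $\sigma$ acts freely on it. All fibres over $O$ are smooth and rationally connected.

**A smooth extension.** By Ehresmann's theorem and (F2), $f^{-1}(O)/\sigma\to O/\sigma$ is a smooth fibre bundle with connected, simply connected fibres. Choose a $\sigma$-stable compact neighbourhood of $K$ with smooth boundary inside the domain of $u$. Outside it, $u$ extends continuously over the vertices, edges and triangles of a triangulation of the quotient surface. We smooth this extension without changing it near $K$.

Thus we may assume that $u$ is an equivariant $C^\infty$ section over $\Sigma$, and that $\bar\partial u$ has compact support in $O$. Here $\bar\partial y$ denotes the antilinear part of the differential of a section $y$. It takes values in the vertical tangent bundle $T_f$.

**Coordinates near $u$.** The map $f$ is a submersion along $u$. Give $E=u^*T_f$ an invariant Hermitian metric. In local holomorphic coordinates, send $(z,x)$ to $x-u(z)\in E_z$. Combine these maps by a partition of unity on $\Sigma$, and average the result with its conjugate.

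This gives an equivariant fibre-preserving map $\psi$ from a neighbourhood of $u(\Sigma)$ to $E$. It is holomorphic on fibres, it vanishes along $u$, and its fibre derivative there is the identity. Hence it identifies a neighbourhood of $u(\Sigma)$ with a neighbourhood of a closed tube $\{|v|\le\rho_0\}\subseteq E$. We take $\rho_0\le1$, and will shrink it finitely many times.

We use $\psi$ to identify sections $y$ near $u$ with sections $v$ of $E$, and its fibre derivative to identify vertical vectors with elements of $E$. Let $P(v)$ be the $E$-valued $(0,1)$-form corresponding to $\bar\partial y$. Since $\psi$ is holomorphic on fibres, the chain rule gives, locally,

$$P(v)=\big(\partial_{\bar z}v+N(z,v)\big)\,d\bar z,\qquad N(z,v)=-(\partial_{\bar z}\psi)\big(z,\psi_z^{-1}(v)\big). \tag{4}$$

The function $N$ is smooth, and holomorphic in $v$.

### 5.2 A convex relaxation

A *field* is a continuous equivariant map $A$ that assigns to each point $(z,v)$ of the tube an element of $(\Lambda^{0,1}\otimes E)_z$. For a section $v$, write $A(v)$ for the form $z\mapsto A(z,v(z))$. Call $A$ *admissible* if every equivariant $W^{1,4}$ solution of

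$$P(v)=A(v),\qquad \|v\|_\infty\le\rho_0,$$

agrees on $K$ with an algebraic section defined over $\mathbb R$.

A *ruling* consists of a coordinate disc $\Delta\subseteq O$ disjoint from $\sigma\Delta$, an open neighbourhood $U\subseteq M$ of $u(\Delta)$, and a holomorphic map

$$s:U\times\mathbb P^1\to M,\qquad f(s(x,w))=f(x),\quad s(x,0)=x.$$

Write $s_w=s(\cdot,w)$. Near any compact subset of $U$ and for small $|w|$, the map $s_w$ has an inverse close to the identity, depending holomorphically on $w$. There we define holomorphic vertical vector fields $\xi_w$ by

$$\xi_w(s_w(x))=\partial_ws(x,w).$$

Given a ruling and $a\in C_c^\infty(\Delta)$, take $a(z)\,\xi_0(z,v)\,d\bar z$ over $\Delta$. Extend it by symmetry over $\sigma\Delta$, and by zero elsewhere. A *relaxed field* is a finite sum of such terms, defined on a sufficiently small tube. Relaxed fields are smooth, holomorphic in $v$, and closed under real linear combinations.

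**Lemma 1.** *Every smooth invariant $E$-valued $(0,1)$-form with compact support in $O$ equals $A(0)$ for some relaxed field $A$.*

*Proof.* Let $b\in O$. By (F2), there is a map $c:\mathbb P^1\to f^{-1}(b)$ with $c(0)=u(b)$ and $c^*T_f$ ample. Then $H^1(c^*T_f(-2))=0$. By (F3) with $j=1$, the derivatives at $0$ of nearby maps through $u(b)$ fill an open subset of $E_b$. Choose such maps, still with ample pullback of $T_f$, whose derivatives form a basis.

By (F3) with $j=0$, evaluation at $0$ has a local holomorphic right inverse through each of these maps. These inverses are rulings over a common small disc about $b$, and their vectors $\xi_0(z,0)$ form a frame of $E$ there. An invariant partition of unity completes the proof. ∎

The next statement is our second hidden convexity result.

**Proposition 1.** *Let $A_0,\dots,A_h$ be relaxed fields, and put $A_\lambda=A_0+\sum_j\lambda_jA_j$ for $\lambda\in\mathbb R^h$ with $|\lambda|\le1$. After shrinking $\rho_0$, there are admissible fields $A^\delta_\lambda$, for all small $\delta>0$, with the following properties.*

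1. *They are jointly continuous in $(z,v,\lambda)$, and bounded uniformly in $\delta$ and $\lambda$.*
2. *Suppose that $\delta_k\to0$, that $\lambda^{(k)}\to\lambda$, and that continuous sections $v_k$ of the tube converge uniformly to $v$. Then $A^{\delta_k}_{\lambda^{(k)}}(v_k)\to A_\lambda(v)$ weakly in $L^4$.*

*Proof.* Write $A_\lambda$ as a finite sum of terms $a_\nu(z,\lambda)\,\xi^\nu_0\,d\bar z_\nu$ and their conjugates. The term $\nu$ comes from a ruling $s^\nu$ over a disc $\Delta_\nu$ with coordinate $z_\nu$. Its coefficient $a_\nu$ is affine in $\lambda$ and supported in a fixed compact set $S_\nu\subseteq\Delta_\nu$. Fix compact neighbourhoods $S'_\nu\subseteq\Delta_\nu$ of the $S_\nu$. Shrink $\rho_0$ so that the tube over $S'_\nu$ lies in the set $U$ of the ruling $s^\nu$.

*Choice of discs.* Each $\Delta_\nu$ embeds in the surface $O/\sigma$, on which we fix a Riemannian metric. Choose a maximal $\delta$-separated set of points $p$ in $\bigcup_\nu S_\nu\subseteq O/\sigma$. Partition this union into Borel sets $C_p$, with $C_p$ within distance $\delta$ of $p$. The open balls of radius $\delta/2$ about the points $p$ are disjoint.

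Consider the pairs $(p,\nu)$ with $C_p\cap S_\nu\ne\varnothing$. For small $\delta$, the ball of radius $\delta$ about $p$ lies in $S'_\nu$, where the coordinate $z_\nu$ distorts lengths by a bounded factor. The number of indices $\nu$ is fixed. So for some $\kappa>0$ independent of $\delta$, we can choose pairwise disjoint discs

$$\Delta_{p\nu}=\{|z_\nu-q_{p\nu}|<\kappa\delta\},$$

each inside the ball of radius $\delta/2$ about its point $p$. We regard $\Delta_{p\nu}$ as a subset of $\Delta_\nu\subseteq O$. These discs and their conjugates are all disjoint.

*The fields.* Fix a smooth function $\chi$ on $\mathbb C$ that vanishes near $0$ and equals $1$ outside the disc of radius $1/2$. On $\Delta_{p\nu}$, write $z=z_\nu$ and $q=q_{p\nu}$, and set

$$m=\int_{C_p}a_\nu(z,\lambda)\,d^2z,\qquad w_{p\nu}(z)=\chi\Big(\frac{z-q}{\kappa\delta}\Big)\,\frac{m}{\pi(z-q)}.$$

Here $d^2z$ is Lebesgue measure. Since $m=O(\delta^2)$, we have $w_{p\nu}=O(\delta)$ and $\partial_{\bar z}w_{p\nu}=O(1)$, uniformly in all parameters. The function $\partial_{\bar z}w_{p\nu}$ has compact support in the disc, and Stokes' theorem gives

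$$\int_{\Delta_{p\nu}}\partial_{\bar z}w_{p\nu}\,d^2z=\frac1{2\sqrt{-1}}\oint\frac{m\,dz}{\pi(z-q)}=m. \tag{5}$$

Over $\Delta_{p\nu}$, define

$$A^\delta_\lambda(z,v)=\xi^\nu_{w_{p\nu}(z)}(z,v)\;\bar\partial w_{p\nu}(z).$$

Extend this by symmetry over the conjugate discs, and by zero elsewhere. For small $\delta$ it is well defined and has property 1.

*Weak convergence.* Put $a^\delta_\nu=\sum_p\partial_{\bar z}w_{p\nu}$, with each summand extended by zero. These functions are uniformly bounded and supported in $S'_\nu$. Let $\varphi$ be continuous on $S'_\nu$, with modulus of continuity $\omega$. Replacing $\varphi$ by $\varphi(p)$ on $C_p$ and on $\Delta_{p\nu}$, and using (5), we obtain

$$\Big|\int\varphi\,(a^\delta_\nu-a_\nu)\,d^2z\Big|\le\omega(\delta)\big(\|a^\delta_\nu\|_{L^1}+\|a_\nu\|_{L^1}\big).$$

The right side tends to $0$ uniformly in $\lambda$. Hence $a^{\delta_k}_\nu(\cdot,\lambda^{(k)})\to a_\nu(\cdot,\lambda)$ weakly in $L^4$.

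Up to a uniform error $O(\delta)$, the field $A^\delta_\lambda$ is the sum of the terms $a^\delta_\nu\,\xi^\nu_0\,d\bar z_\nu$ and their conjugates. The factors $\xi^\nu_0(z,v_k(z))$ converge uniformly. This proves property 2.

*Admissibility.* Let $y$ be the section of $f$ corresponding to an equivariant solution of $P(v)=A^\delta_\lambda(v)$. By Weyl's lemma, $y$ is holomorphic away from the supports of the forms $\bar\partial w_{p\nu}$ and their conjugates.

On a disc $\Delta_{p\nu}$, drop the indices and put $x(z)=s_{w(z)}^{-1}(y(z))$. This is a $W^{1,4}$ section. Since $s$ is holomorphic and $y=s(x,w)$, the chain rule gives

$$\bar\partial y=ds_w(\bar\partial x)+\xi_w(y)\,\bar\partial w.$$

The equation for $y$ says that $\bar\partial y$ equals the last term. Thus $\bar\partial x=0$, and $x$ is holomorphic. Because $s$ is defined for all $w\in\mathbb P^1$, the formula

$$\widehat y(z)=s\Big(x(z),\ \frac{m}{\pi(z-q)}\Big)$$

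defines a holomorphic section on the whole disc, including at $z=q$. It equals $y$ near the boundary, where $\chi=1$.

Replace $y$ by $\widehat y$ on every disc, and symmetrically on the conjugate discs. The result is an equivariant holomorphic section over $\Sigma$. It agrees with $y$ on $K$, because all the discs lie in $O$. ∎

### 5.3 Proof of Theorem 3

By Lemma 1, there is a relaxed field $A_0$ with $A_0(0)=P(0)$. Let $D$ be the linearization of $P-A_0$ at $v=0$. By (4), it is a complex-linear Cauchy–Riemann operator on $E$, and it commutes with $\sigma$.

A holomorphic form that vanishes on $O$ is zero. By (F5), smooth forms with compact support in $O$ therefore surject onto the cokernel of $D$. Averaging under $\sigma$ gives the same statement for invariant sections and forms, which we indicate by a subscript $\sigma$. So there are smooth invariant forms $\beta_1,\dots,\beta_h$, compactly supported in $O$, such that

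$$L:W^{1,4}_\sigma\times\mathbb R^h\to L^4_\sigma,\qquad L(v,\lambda)=Dv-\sum_j\lambda_j\beta_j,$$

is surjective. Its kernel is finite dimensional, so it has a bounded right inverse $T$. By (F5), $T$ is compact as a map into $C^0\times\mathbb R^h$. We give the latter space the norm $\|(v,\lambda)\|=\|v\|_\infty+|\lambda|$.

By Lemma 1, choose relaxed fields $A_j$ with $A_j(0)=\beta_j$. Let $A_\lambda$ and $A^\delta_\lambda$ be as in Proposition 1. By (4) and Taylor's theorem,

$$P(v)-A_\lambda(v)=L(v,\lambda)+Q(v,\lambda),\qquad \|Q(v,\lambda)\|_\infty\le C\|(v,\lambda)\|^2, \tag{6}$$

where $Q$ involves no derivatives of $v$. For equivariant $v$ with $\|(v,\lambda)\|\le\rho_0$, define

$$\Theta_\delta(v,\lambda)=T\big(A^\delta_\lambda(v)-A_\lambda(v)-Q(v,\lambda)\big).$$

This map is continuous for $\|\cdot\|$. The argument of $T$ is uniformly bounded. Hence the first component of $\Theta_\delta$ has $W^{1,4}$ norm at most a constant $C_1$ independent of $\delta$, $v$ and $\lambda$.

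Let $\rho\in(0,\rho_0]$ be so small that $\|TQ(v,\lambda)\|\le\rho/2$ whenever $\|(v,\lambda)\|\le\rho$. By (6), every sufficiently small $\rho$ qualifies. Set

$$\mathcal C=\big\{(v,\lambda)\in W^{1,4}_\sigma\times\mathbb R^h:\ \|(v,\lambda)\|\le\rho,\ \ \|v\|_{W^{1,4}}\le C_1\big\}.$$

This set is nonempty and convex. It is compact in $C^0\times\mathbb R^h$, by (F5) and the weak compactness of balls in $W^{1,4}$.

We claim that

$$\sup_{(v,\lambda)\in\mathcal C}\big\|T\big(A^\delta_\lambda(v)-A_\lambda(v)\big)\big\|\longrightarrow0\qquad\text{as }\delta\to0.$$

If not, there are $\delta_k\to0$ and points $(v_k,\lambda^{(k)})\in\mathcal C$ along which this norm stays bounded away from zero. By compactness we may assume that the points converge. Proposition 1 then shows that the arguments of $T$ tend weakly to $0$ in $L^4$. As $T$ is compact, their images tend to $0$ in norm, a contradiction.

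For small $\delta$, it follows that $\Theta_\delta(\mathcal C)\subseteq\mathcal C$. Schauder's theorem gives a fixed point $(v,\lambda)$. Applying $L$ to the fixed point equation and using (6), we find

$$P(v)=A^\delta_\lambda(v),\qquad\|v\|_\infty\le\rho.$$

Since $A^\delta_\lambda$ is admissible, $v$ agrees on $K$ with an algebraic section defined over $\mathbb R$. As $\rho\to0$, these sections converge to $u$ uniformly on $K$. ∎

### 5.4 Proof of Corollary 1

For (1) and (2), resolution of singularities gives a smooth projective model $\mathcal X\to B$ of $X$. Assertion (1) is Theorem 3 with $K=\varnothing$.

For (2), view the complex curve as a curve over $\mathbb R$. Then $\Sigma$ consists of two conjugate components and $B(\mathbb R)$ is empty. Points of $X$ over finitely many completions of $F$ extend to formal sections of $\mathcal X$. The map $f$ is a submersion along these, so their $r$-jets are realized by holomorphic germs. Apply Theorem 3 to these germs and their conjugates.

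For (3), apply Theorem 3 to $X\times\Gamma\to\Gamma$, prescribing a nonconstant $1$-jet at one point and its conjugate at the conjugate point.

For (4), first approximate the given map by a real analytic one. This extends equivariantly and holomorphically to an annulus about $\mathbb P^1(\mathbb R)$. Apply Theorem 3 to $X\times\mathbb P^1\to\mathbb P^1$, with $K$ a smaller closed annulus. The Cauchy estimates give $C^\infty$ convergence on $\mathbb P^1(\mathbb R)$. ∎

## 6 Obstructions to further generalization

### 6.1 The image in Theorem 1 need not be convex

The map $\Phi(x_1,x_2,x_3)=(x_1^2,x_1x_2,x_2^2)$ is balanced, with $y_1=(0,0,1)$. Its image of the sphere contains $(1,0,0)$ and $(0,0,1)$, but not their midpoint.

### 6.2 Sharpness of Theorem 2

Let $F$ be finitely generated of transcendence degree $i$. Choose regular parameters $t_1,\dots,t_i$ at a smooth closed point of a model of $F$. They define a valuation with values in $\mathbb Z^i$ that sends the $t_j$ to the standard basis. The nonzero terms of the classical form

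$$\sum_{\alpha\in\{0,\dots,d-1\}^i}t^\alpha x_\alpha^d$$

have distinct valuations modulo $d\mathbb Z^i$, so they cannot cancel. Thus $d^i$ variables do not suffice.

Nonreality is also necessary. Without it, $x_1^2+\dots+x_n^2$ has no nontrivial zero for any $n$.

### 6.3 The hypotheses of Theorem 3

The condition $B(\mathbb R)\subseteq K$ cannot be dropped, since $\Gamma\times\mathbb P^1\to\mathbb P^1$ has no real section.

Rational connectedness cannot be weakened to uniruledness. Let $Y$ be an elliptic curve. Every morphism $\mathbb P^1\to\mathbb P^1\times Y$ has constant second component, so jets cannot be prescribed.

## 7 Summary and open questions

Two convex relaxations gave Lang's conjecture in every degree and dimension, and tight approximation for rationally connected fibrations over real and complex curves. We leave two questions open.

**Other real closed fields.** Theorem 2 holds over every real closed field, whereas Section 5 uses analysis over $\mathbb R$ and gives no degree bounds. Does Corollary 1(1) hold over all real closed fields?

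**Algorithms.** The proof of Theorem 1 supplies a direction of negative curvature at every interior point. Can it be turned into a polynomial-time algorithm for finding approximate solutions of (1) when $\Phi$ is balanced?

## References

1. A. Andreotti and T. Frankel, The Lefschetz theorem on hyperplane sections, *Ann. of Math.* 69 (1959).
2. I. Bárány, A generalization of Carathéodory's theorem, *Discrete Math.* 40 (1982).
3. O. Benoist, The period-index problem for real surfaces, *Publ. Math. IHÉS* 130 (2019).
4. O. Benoist and O. Wittenberg, The tight approximation property, *J. reine angew. Math.* 776 (2021).
5. J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
6. O. Debarre, *Higher-Dimensional Algebraic Geometry*, Springer, 2001.
7. S. K. Donaldson, The approximation of instantons, *Geom. Funct. Anal.* 3 (1993).
8. R. Elman and T. Y. Lam, Quadratic forms and the $u$-invariant I, *Math. Z.* 131 (1973).
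9. A. Gournay, A Runge approximation theorem for pseudo-holomorphic maps, *Geom. Funct. Anal.* 22 (2012).
10. T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, *J. Amer. Math. Soc.* 16 (2003).
11. M. Gromov, *Partial Differential Relations*, Springer, 1986.
12. B. Hassett and Y. Tschinkel, Weak approximation over function fields, *Invent. Math.* 163 (2006).
13. J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
14. J. Kollár, Y. Miyaoka and S. Mori, Rationally connected varieties, *J. Algebraic Geom.* 1 (1992).
15. S. Lang, On quasi algebraic closure, *Ann. of Math.* 55 (1952).
16. S. Lang, The theory of real places, *Ann. of Math.* 57 (1953).
17. D. McDuff and D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.
18. A. Pfister, *Quadratic Forms with Applications to Algebraic Geometry and Topology*, Cambridge University Press, 1995.
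19. A. Ramachandran, K. Shu and A. L. Wang, Hidden convexity, optimization, and algorithms on rotation matrices, *Math. Oper. Res.* 50 (2025); arXiv:2304.08596.
20. Z. Tian, Weak approximation for cubic hypersurfaces, *Duke Math. J.* 164 (2015).
21. E. Witt, Theorie der quadratischen Formen in beliebigen Körpern, *J. reine angew. Math.* 176 (1937).
22. *Rank-two scalar compressions and the dimension threshold for a correctable qubit*, arXiv:2612.14414 (2026).
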